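\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem*{thmfour}{Theorem 4}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Dispersion for lattice sums and the mean square of $|\zeta(\frac12+it)|$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the error term in the mean square of the zeta function
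on the critical line is $O(T^{16/51+\ve})$. This contains the two theorems of
Bourgain and Watt. The proof uses neither decoupling nor resonance curves. It rests
on a classical dispersive inequality and an average over the space of plane lattices.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the size of the two quantities
\[
I(t,U)=\frac1{2U}\int_{t-U}^{t+U}\bigl|\zeta(\tfrac12+i\tau)\bigr|^2d\tau,\qquad
E(T)=\int_0^T\bigl|\zeta(\tfrac12+it)\bigr|^2dt-T\Bigl(\log\frac T{2\pi}+2\gamma-1\Bigr),
\]
where $\gamma$ is Euler's constant. The results are as follows.

\begin{thmthree}
For each $\ve>0$ we have $I(t,t^{16/51+\ve})=O(\log t)$ as $t\to\infty$.
\end{thmthree}

\begin{thmfour}
For each $\ve>0$ we have $E(T)=O(T^{16/51+\ve})$ as $T\to\infty$.
\end{thmfour}

Bourgain and Watt \cite{BW} proved these statements with the exponents $1273/4053$
and $1515/4816$, respectively. Both of their theorems follow from ours, since
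\[
\frac{16}{51}=0.313725\ldots,\qquad \frac{1273}{4053}=0.314088\ldots,\qquad
\frac{1515}{4816}=0.314576\ldots.
\]
Earlier exponents for $E(T)$ include $7/22$ \cite{HH} and $131/416$ \cite{W}.
The preprint \cite{BW2}, which announced $517/1648=0.313713\ldots$, was withdrawn.

All this work descends from the method of Bombieri and Iwaniec \cite{BI}, in the form
given to it by Iwaniec and Mozzochi \cite{IM}. A long sum is cut into short ones, and a
large sieve reduces their estimation to a mean value (the first spacing problem) and a
count of coincidences (the second). In \cite{BW} the first is treated by decoupling
\cite{BD} and multilinear restriction, and the second by Huxley's resonance curves
\cite{H}. We keep the plan but need none of these tools. Apart from basic Fourier
analysis and the divisor bound, we quote only Atkinson's formula, Siegel's mean value
theorem and van der Corput's derivative tests.

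Here is an outline. Atkinson's formula leads to a sum over integer points $(a,b)$ with
$ab\asymp N$. We cut this region into thin sectors, each holding about $n$ points.
Hyperbolic rotations carry the sectors onto one another, so each short sum is bounded
by a value of a single maximal function $M(\Lambda)$ on the space of lattices of
covolume $1/n$. No Poisson summation is needed. A fourth moment of size $n^3$ for $M$
would correspond to the exponent $7/22$. We prove instead that the \emph{excess} of $M$
over a constant multiple of $n^{7/10}$ has fourth moment $O(n^{14/5+\ve})$ (Theorem~1).
The reason is that the short sum evolves like a solution of the wave equation when the
lattice is stretched. A large value forces the local energy of this wave to exceed twice
its mean, which is rare, and dispersion prevents the large value from lasting. The gain
is enough to let us use the second spacing count in its original, elementary form.

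The closest earlier idea is due to Cen, Gao, Zhang and Zhang \cite{CGZZ}, who showed
that it pays to carry a distribution estimate through the large sieve rather than a
single moment. They derive their estimate from the wave envelope theorem of Guth and
Maldague \cite{GM}. With several further tools they reach $209/670$ in the circle
problem, improving on \cite{LY}, and Wang \cite{Wa} reaches $293/940$ in the circle and
divisor problems. These exponents are smaller than $16/51$, but they concern other error
terms. We have aimed at a short proof rather than the best exponent.

Several ingredients are borrowed. Comparing a local energy with its mean is the high--low
idea of \cite{GSW,GMW}. Proposition~\ref{p1} is the Strichartz inequality with its usual
$TT^*$ proof (see \cite{GV}). The unfolding in Section~3 is in the manner of Siegel
\cite{S} and Rogers \cite{R}, and passing to a space of lattices is familiar from, for
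example, \cite{EM}. Section~6 is the matrix count of \cite{BI,IM} in other coordinates,
and Section~7 adapts the H\"older form of the double large sieve from \cite[\S5]{BW}.

Sections 2--4 establish Theorem 1. Sections 5--7 deduce from it an exponential sum
estimate, Theorem 2, which is applied to the zeta function in Section 8.

\section{A dispersive inequality for lattice sums}

In Sections 2--4, $n$ is a sufficiently large real number, and $X,D,\rho$ are real
parameters with
\begin{equation}\label{par}
X\gg n^{7/5},\qquad |D|\le n^2/X,\qquad \rho=n^{1/5}.
\end{equation}
We write $e(x)=e^{2\pi ix}$ and $x_+=\max(x,0)$. The notation $A\lessapprox B$ means that
$A\ll_\ve X^\ve B$ for every $\ve>0$. For $v=(u,w)\in\R^2$ with $u>0$, put
\[
\Phi(v)=w^2/u,\qquad \varphi(v)=Du^3-X\Phi(v),\qquad
\Omega_R=\{1/R\le u\le R,\ |w|\le R\}.
\]
The letter $R$ always denotes a fixed constant.

Call a smooth function \emph{tame} if it and each of its derivatives are bounded
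independently of the parameters. A \emph{cutoff} is a tame function supported in some
$\Omega_R$. A cutoff $\psi$ has $\|\widehat\psi\|_1\ll1$. Hence, by Fourier inversion,
every finite sum satisfies
\begin{equation}\label{cut}
\sup_{x\in\R^2}\Bigl|\sum_v c_v\psi(v)e(x\cdot v)\Bigr|
\ll\sup_{x\in\R^2}\Bigl|\sum_v c_ve(x\cdot v)\Bigr|.
\end{equation}

Let $\cL$ be the set of lattices in $\R^2$ of covolume $1/n$. For $\Lambda\in\cL$, let
$\lambda=\lambda(\Lambda)$ be the length of a shortest nonzero vector. The lattice lies
on lines parallel to that vector at spacing $1/(n\lambda)$, so
\begin{equation}\label{count}
\#\{v\in\Lambda:0<|v|\le r\}\ll nr^2+r/\lambda\qquad(r>0).
\end{equation}
Put $\cL_R=\{\Lambda\in\cL:\lambda(\Lambda)\ge\rho/(Rn)\}$. A lattice in $\cL_R$ has
$O(n)$ points in $\Omega_R$, and $O(n/\rho^2)$ points with $0<|v|\le R/\rho$.

Fix a real cutoff $\eta$ equal to $1$ on $\Omega_{40}$, and let
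\[
K_\tau(x)=\int\eta(v)e\bigl(x\cdot v-\tau\Phi(v)\bigr)\,dv .
\]

\begin{proposition}\label{p1}
For $f\in L^2(\R^2)$,
\[
\|K_\tau*f\|_\infty\ll\|f\|_2,\qquad
\int_0^\rho\|K_\tau*f\|_\infty^4\,d\tau\ll\|f\|_2^4\log\rho .
\]
\end{proposition}

\begin{proof}
The first bound follows from Cauchy--Schwarz and Plancherel. Since
$\partial_w^2\Phi\asymp1$, the second derivative test for integrals
\cite[Chapter 4]{T}, applied in $w$, gives
\[
\int\eta(v)^2e\bigl(x\cdot v-\tau\Phi(v)\bigr)dv\ll(1+|\tau|)^{-1/2}
\]
uniformly in $x$. So for any measurable $x(\tau)$ and any $c\in L^{4/3}[0,\rho]$,
\begin{align*}
\Bigl|\int_0^\rho c(\tau)(K_\tau*f)(x(\tau))\,d\tau\Bigr|^2
&\le\|f\|_2^2\int\eta(v)^2\Bigl|\int_0^\rho c(\tau)
 e\bigl(x(\tau)\cdot v-\tau\Phi(v)\bigr)d\tau\Bigr|^2dv\\
&\ll\|f\|_2^2\int_0^\rho\!\!\int_0^\rho
 \frac{|c(\tau)c(\tau')|}{(1+|\tau-\tau'|)^{1/2}}\,d\tau\,d\tau'
\ll\|f\|_2^2\,\|c\|_{4/3}^2(\log\rho)^{1/2}.
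\end{align*}
The last step is Young's inequality, with the kernel in $L^2[-\rho,\rho]$. The second
bound follows by duality.
\end{proof}

\begin{proposition}\label{p2}
Let $\Lambda\in\cL_{100}$, and let $(c_v)$ be supported on $\Lambda\cap\Omega_{40}$ with
$|c_v|\le1$. Put
\[
Q_\tau(x)=\sum_vc_ve\bigl(x\cdot v-\tau\Phi(v)\bigr),\qquad
\cC(h)=\sum_vc_{v+h}\overline{c_v}\quad(h\in\Lambda).
\]
There is an absolute constant $C_0$ such that
\begin{equation}\label{disp}
\int_0^\rho\bigl(\|Q_\tau\|_\infty-C_0\rho\sqrt n\bigr)_+^4\,d\tau
\ll n\rho^2\log\rho\sum_{0<|h|\le1/\rho}|\cC(h)|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We have $Q_\tau=K_\tau*Q_0$ and $|Q_0|\ll n=\rho^5$. For a suitable constant $C$,
integration by parts gives $K_\tau(x)\ll|x|^{-7}$ when $0\le\tau\le\rho$ and
$|x|\ge C\rho$. Let $f_z$ be the restriction of $Q_0$ to the disc of radius $(C+1)\rho$
about $z\in\R^2$. Then
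\begin{equation}\label{loc}
Q_\tau(x)=(K_\tau*f_z)(x)+O(1)\qquad(|x-z|\le\rho,\ 0\le\tau\le\rho).
\end{equation}
Fix an even Schwartz function $W\ge0$ such that $W(x)\ge1$ for $|x|\le C+1$ and
$\widehat W$ is supported in the unit disc. Then $\|f_z\|_2^2$ is at most the local energy
\[
\cE(z)=\int|Q_0(x)|^2\,W\Bigl(\frac{x-z}\rho\Bigr)dx
=\rho^2\sum_{h\in\Lambda}\widehat W(\rho h)\,\cC(h)\,e(h\cdot z).
\]
Its mean value is $\cE_0=\rho^2\widehat W(0)\cC(0)\ll\rho^2n$.

We claim that, if $C_0$ is large enough, then for every $z$
\begin{equation}\label{hl}
\int_0^\rho\sup_{|x-z|\le\rho}\bigl(|Q_\tau(x)|-C_0\rho\sqrt n\bigr)_+^4\,d\tau
\ll(\cE(z)-\cE_0)^2\log\rho .
\end{equation}
If $\cE(z)\le2\cE_0$, the left side vanishes, by \eqref{loc} and the first bound of
Proposition~\ref{p1}. Otherwise $\|f_z\|_2^2\le2(\cE(z)-\cE_0)$, and the claim follows from
\eqref{loc} and the second bound.

Now integrate \eqref{hl} over $z\in\R^2/\Lambda^*$, a torus of area $n$. The dual lattice
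$\Lambda^*$ is $n\Lambda$ turned through a right angle, so its nonzero vectors have length
$\gg\rho$. Each disc of radius $\rho$ therefore covers an area $\gg\rho^2$ of the torus.
Taking the disc centred at a point where $|Q_\tau|$ is greatest, we see that the integral
of the left side is $\gg\rho^2$ times the left side of \eqref{disp}. By Parseval, the
integral of the right side is $\ll n\rho^4\log\rho\sum_{0<|h|\le1/\rho}|\cC(h)|^2$.
\end{proof}

\section{A mean value over the space of lattices}

Give $G=SL_2(\R)$ the bi-invariant measure $dg=dg_{11}\,dg_{12}\,dg_{21}/|g_{11}|$. Let
$\mu$ be the corresponding $G$-invariant measure on $\cL\cong G/SL_2(\Z)$. Its total mass
is a finite absolute constant, and for $\Lambda'\in\cL$ and measurable $f\ge0$ on $G$ we
have the unfolding formula
\begin{equation}\label{unf}
\int_\cL\ \sum_{g:\ g\Lambda'=\Lambda}f(g)\,d\mu(\Lambda)=\int_Gf(g)\,dg .
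\end{equation}
Siegel's theorem \cite{S} states that, for measurable $f\ge0$ on $\R^2$,
\begin{equation}\label{sieg}
\int_\cL\ \sum_{0\ne v\in\Lambda}f(v)\,d\mu(\Lambda)=\mu(\cL)\,n\int_{\R^2}f(v)\,dv .
\end{equation}

Define
\begin{gather*}
\Psi(h,p,p')=\Phi(p+h)-\Phi(p-h)-\Phi(p'+h)+\Phi(p'-h),\\
\cN_R(\Lambda)=\sum_{h,p,p'}\frac1{1+n\rho\,|\Psi(h,p,p')|}.
\end{gather*}
The sum runs over $h,p,p'\in\Lambda$ such that $0<|h|\le R/\rho$, $p,p'\in\Omega_R$, and
$h$ is parallel either to both of $p,p'$ or to neither.

\begin{proposition}\label{p3}
We have $\displaystyle\int_{\cL_R}\cN_R\,d\mu\lessapprox n^2/\rho^2$.
\end{proposition}

\begin{proof}
First take the terms with $p$ parallel to $p'$. There are $O(n/\rho^2)$ choices of $h$.
Both $p$ and $p'$ are multiples of a primitive vector $v$ with $\rho/(Rn)\le|v|\le2R$,
and each $v$ gives $O(|v|^{-2})$ pairs. By \eqref{sieg}, these terms contribute
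$O(n^2\rho^{-2}\log n)$.

In the remaining terms,
\[
k_1=n\det(h,p),\qquad k_2=n\det(h,p'),\qquad k_3=n\det(p,p')
\]
are nonzero integers of size $O(n)$. Let $z,u,u'$ be the first coordinates of $h,p,p'$.
The linear relation between the three vectors gives $k_1u'=k_2u-k_3z$. Suppose that
$h=(z,z_2)$ with $z\ne0$. For a vector $v$ with first coordinate $u_v>0$ we have
\[
\Phi(v)=\frac{z_2^2u_v+2z_2\det(h,v)}{z^2}+\frac{\det(h,v)^2}{z^2u_v}.
\]
Hence
\[
\Phi(p+h)-\Phi(p-h)=\frac{2z_2^2}{z}-\frac{2k_1^2}{n^2z(u^2-z^2)}.
\]
Subtract the same formula for $p'$, and use $k_1u'=k_2u-k_3z$ in the numerator. This gives
\begin{equation}\label{Psi}
\Psi(h,p,p')=\frac{2\,(2k_2k_3u-\kappa z)}{n^2(u^2-z^2)(u'^2-z^2)},\qquad
\kappa=k_2^2+k_3^2-k_1^2 .
\end{equation}
The identity extends to $z=0$ by continuity. Its denominator is $\asymp n^2$.

Write $\Lambda=n^{-1/2}g\Z^2$ and $(h,p,p')=n^{-1/2}g(h_0,p_0,p_0')$. We sort the integer
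triples $(h_0,p_0,p_0')$ with given $k_1,k_2,k_3$ into $SL_2(\Z)$-orbits. The action on
such triples is free. Put $\delta=\gcd(k_1,k_2)$. Every orbit contains a triple
\[
h_0=(j,0),\quad p_0=(l,k_1/j),\quad p_0'=(l',k_2/j),\qquad
j>0,\quad j\mid\delta,\quad 0\le l<|k_1|/j .
\]
The equation $lk_2/j-l'k_1/j=k_3$ has at most $\delta/j$ solutions with $l$ in this range.
So there are $O(\delta\log n)$ orbits.

By \eqref{unf}, the integral over $\cL$ of the sum over one orbit is an integral over
$g\in G$. The matrix with columns $p=(u,w)$ and $h$ has determinant $-k_1/n$. Dividing its
second column by this number gives a right translate of $g$. Therefore
\[
dg=\frac n{|k_1|}\,\frac{du\,dw\,dz}{u}.
\]
By \eqref{Psi}, one orbit contributes
\[
\ll\frac n{|k_1|}\int_{|z|\le R/\rho}\int_{1/R}^R
\frac{du\,dz}{1+(\rho/n)\,|2k_2k_3u-\kappa z|}
\ll\frac{n^2\log n}{\rho^2\,|k_1k_2k_3|}.
\]
It remains to note that $\sum\gcd(k_1,k_2)/|k_1k_2k_3|\ll(\log n)^4$, the sum being over
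$0<|k_i|\ll n$.
\end{proof}

\section{The first spacing problem}

Fix a cutoff $\chi$ that equals $1$ on $\Omega_{10}$ and is supported in $\Omega_{20}$. Put
\[
M(\Lambda)=\sup_{x\in\R^2}\Bigl|\sum_{v\in\Lambda}\chi(v)\,
e\bigl(\varphi(v)+x\cdot v\bigr)\Bigr|,\qquad
M^*(\Lambda)=\bigl(M(\Lambda)-C_1n^{7/10}\bigr)_+ ,
\]
where $C_1$ is a sufficiently large constant. Note that $n^{7/10}=\rho\sqrt n$. We use two
families of elements of $G$:
\[
\alpha_y(u,w)=(y^{-1/3}u,\ y^{1/3}w),\qquad\beta_s(u,w)=(u+sw,\ w).
\]

\begin{proposition}\label{p4}
For $\Lambda\in\cL_{100}$ we have
$\displaystyle\int_1^2M^*(\alpha_y\Lambda)^4\,dy\lessapprox n\rho\,\cN_{100}(\Lambda)$.
\end{proposition}

\begin{proof}
We have $\varphi(\alpha_yv)=Du^3/y-Xy\Phi(v)$. For $\frac12\le y\le2$, apply
Proposition~\ref{p2} with $c_v=e(\varphi(\alpha_yv))$ on $\Lambda\cap\Omega_{40}$, and write
$\cC_y$ for $\cC$. Let $y'=y+\tau/X$ with $0\le\tau\le\rho$. Since $|D|\rho/X\ll1$, the function
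\[
\chi(\alpha_{y'}v)\,e\bigl(Du^3(1/y'-1/y)\bigr)
\]
is a cutoff supported in $\Omega_{40}$. So \eqref{cut} gives
$M(\alpha_{y'}\Lambda)\ll\|Q_\tau\|_\infty$. If $C_1$ is large enough, it follows that
$M^*(\alpha_{y'}\Lambda)\ll(\|Q_\tau\|_\infty-C_0\rho\sqrt n)_+$. Integrating \eqref{disp}
over $y$ and dividing by $\rho$, we obtain
\begin{equation}\label{mid}
\int_1^2M^*(\alpha_y\Lambda)^4\,dy\lessapprox
n\rho\sum_{0<|h|\le1/\rho}\int_{1/2}^2|\cC_y(h)|^2\,dy .
\end{equation}

Index the terms of $\cC_y(h)$ by $p=2v+h\in\Lambda\cap\Omega_{100}$. Split the sum in two,
according to whether $p$ is parallel to $h$, and expand the square of each part. As $\Phi$
is homogeneous of degree one, the pair $p,p'$ contributes
\[
\int_{1/2}^2e(B/y-Ay)\,dy,\qquad A=\tfrac12X\Psi(h,p,p'),\quad |B|\ll|D|/\rho .
\]
If $|A|\ge8|B|$, this is $O(1/|A|)$ by the first derivative test. Otherwise it is
$\ll|B|^{-1/2}\ll|B|^{1/2}/|A|$ by the second. By \eqref{par},
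\[
\frac{(1+|B|)^{1/2}}X\ll\frac1X+\frac{n^{9/10}}{X^{3/2}}\ll n^{-6/5}=\frac1{n\rho}.
\]
The integral is also $O(1)$, so it is $\ll(1+n\rho|\Psi|)^{-1}$. Insert this in \eqref{mid}.
\end{proof}

\begin{thmone}
Let $\cO\subset\cL_2$ be compact, and put $\cO'=\bigcup_{1\le y\le2}\alpha_y^{-1}\cO$.
Suppose that there are $Z\ge1$ numbers $s\in[0,1/n]$ for which the sets $\beta_s\cO'$ are
pairwise disjoint. Then
\[
\int_\cO M^*(\Lambda)^4\,d\mu(\Lambda)\lessapprox n^{14/5}/Z .
\]
\end{thmone}

\begin{proof}
We have $\cO'\subset\cL_{100}$. The invariance of $\mu$ and Proposition~\ref{p4} give
\[
\int_\cO (M^*)^4\,d\mu\le\int_{\cO'}\int_1^2M^*(\alpha_y\Lambda)^4\,dy\,d\mu(\Lambda)
\lessapprox n\rho\int_{\cO'}\cN_{100}\,d\mu .
\]
For $0\le s\le1/n$, the gradient of $\Phi\circ\beta_s-\Phi$ is $O(1/n)$ on $\Omega_{200}$.
Applying $\beta_s$ to $h,p,p'$ thus changes $\Psi$ by $O(1/(n\rho))$, and so
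$\cN_{100}(\Lambda)\ll\cN_{200}(\beta_s\Lambda)$. Also $\beta_s\cO'\subset\cL_{200}$. By
disjointness and Proposition~\ref{p3},
\[
Z\int_{\cO'}\cN_{100}\,d\mu\ll\sum_s\int_{\beta_s\cO'}\cN_{200}\,d\mu
\le\int_{\cL_{200}}\cN_{200}\,d\mu\lessapprox n^2/\rho^2 .
\]
Finally $n^3/\rho=n^{14/5}$.
\end{proof}

\section{An application: exponential sums with the divisor function}

\begin{thmtwo}
Let $V$ be a tame function supported in $[1,2]$. Let $N,F\ge1$ and $D\in\R$ satisfy
$N\ll F^{19/35}$ and $|D|\le N^2/F$. Then, for either sign and each $\ve>0$,
\[
S:=\sum_{m\ge1}(\pm1)^md(m)\,V\bigl(\sqrt{m/N}\bigr)\,
e\bigl(F(m/N)^{1/2}+D(m/N)^{3/2}\bigr)\ll N^{7/10}F^{3/25+\ve}.
\]
\end{thmtwo}

The proof ends in Section 7. Define $X,P,n$ by
\[
F=8X^5,\qquad P=X^2,\qquad N=nP .
\]
The hypotheses give the conditions on $X$ and $D$ in \eqref{par}, and the assertion becomes
$S\lessapprox Pn^{7/10}$. This is trivial if $n\ll1$, so we assume that $n$ is large.

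Write $m=ab$. Fix a smooth even function $\omega$ supported in $[-1,1]$ with
$\sum_{j\in\Z}\omega(x-j)=1$. Then $S=\sum_{t\in P^{-1}\Z}S_t$, where $S_t$ is the sum over
$a,b\ge1$ with the extra weight $\omega(P\xi)$, and
\[
\xi=\tfrac12\log(b/a)-t .
\]
By symmetry $S_{-t}=S_t$. We divide the relevant $t\ge0$ into $O(\log X)$ blocks
\[
\cT_Y=\{t\in P^{-1}\Z:\ Y\le e^{2t}<2Y\},\qquad Y=1,2,4,\dots,\quad Y\ll N .
\]
Each block has $O(P)$ members.

\begin{lemma}\label{l1}
If $Y\ge P/n$, then $\sum_{t\in\cT_Y}S_t\ll Pn^{7/10}$.
\end{lemma}

\begin{proof}
Van der Corput's fourth derivative test \cite[Theorem 5.13]{T} states that, if $f$ is real
and $|f^{(4)}|\asymp\lambda_4$ on an interval of length $O(B)$, $B\ge1$, then the sum of
$e(f(b))$ over that interval is $\ll B\lambda_4^{1/14}+B^{3/4}\lambda_4^{-1/14}$.

In our block $b\asymp B=\sqrt{NY}$, where $X^2\le B\ll X^3$, and $a$ takes $O(N/B)$ values.
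Fix $a$. The sign $(\pm1)^{ab}$ adds at most a linear term to the phase, so
$\lambda_4=X^5/B^4$. The weight has bounded variation in $b$, since the $\omega$'s of
consecutive $t$ add up to $1$ except at the two ends of the block. The sum over $b$ is therefore
\[
\ll B\bigl((X^5/B^4)^{1/14}+(B/X^{10})^{1/28}\bigr)\ll BX^{-3/14}\ll Bn^{-3/10}.
\]
Summing over $a$ gives $O(Nn^{-3/10})$, as required.
\end{proof}

From now on $Y<P/n$. We introduce the lattices
\[
\Lambda_t=J\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}\Z^2\in\cL,\qquad
J=\frac1{\sqrt N}\begin{pmatrix}1/2&1/2\\-P&P\end{pmatrix}.
\]
For $a,b\ge1$ and $r=\sqrt{ab/N}$, the point of $\Lambda_t$ belonging to $(a,b)$ is
\begin{equation}\label{coord}
v=(u,w)=(r\cosh\xi,\ 2Pr\sinh\xi).
\end{equation}
Let
\[
\cB=\{g\in G:\ |g_{11}-1|\le1/X,\ |g_{12}|\le1/X,\ |g_{21}|\le1\}.
\]
This set has measure $|\cB|\asymp X^{-2}=1/P$, and $g_{22}=1+O(1/X)$ on it.

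\begin{lemma}\label{l2}
For every $g\in\cB$ we have $S_t\ll M(g\Lambda_t)$.
\end{lemma}

\begin{proof}
By \eqref{coord}, the weight $V(r)\omega(P\xi)$ is a cutoff in $v$, supported in
$[1,3]\times[-5,5]$. All points of $\Lambda_t$ in this rectangle have $a,b\ge1$. On it,
\[
r=\Bigl(u^2-\frac{w^2}{4P^2}\Bigr)^{1/2}=u-\frac{\Phi(v)}{8P^2}+O(P^{-4}),
\]
and the error has all its derivatives $O(P^{-4})$. Thus $Fr+Dr^3-Fu-\varphi(v)$ is tame.
Moreover
\[
(-1)^{ab}=\tfrac12\bigl(1+(-1)^a+(-1)^b-(-1)^{a+b}\bigr)
\]
is a combination of four functions of the form $e(x\cdot v)$. Hence
\[
S_t\ll\sup_x\Bigl|\sum_{v\in\Lambda_t}\psi(v)e\bigl(\varphi(v)+x\cdot v\bigr)\Bigr|
\]
for a cutoff $\psi$ supported in the same rectangle.

Put $c=g_{21}$. We have the identity $\varphi(u,w+cu)=\varphi(u,w)-X(2cw+c^2u)$. The matrix
$g$ differs from this shear by $O(1/X)$, and $\varphi/X$ is tame. So
$\varphi(v)-\varphi(gv)$ is a linear function plus a tame one. Since $\chi(gv)=1$ on the
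support of $\psi$, the lemma follows from \eqref{cut} with $c_v=\chi(gv)e(\varphi(gv))$.
\end{proof}

\begin{lemma}\label{l3}
The sum of $|S_t|$ over those $t\in\cT_Y$ with $\Lambda_t\notin\cL_1$ is
$\lessapprox Pn^{2/5}$.
\end{lemma}

\begin{proof}
For such $t$ we have $\lambda=\lambda(\Lambda_t)<\rho/n$, so
$S_t\ll n+1/\lambda\ll\rho/\lambda$ by \eqref{count}. Let a shortest vector $(u,w)$ belong
to $(a,b)\in\Z^2$. If $ab\le0$, then $|w|\ge P/\sqrt{2NY}>1/\sqrt2$, which is impossible.
So we may take $a,b\ge1$, and \eqref{coord} gives
\[
r\le\lambda<\rho/n,\qquad P|\xi|\le\rho/(nr).
\]
A given pair $(a,b)$ therefore arises from $O(\rho/(nr))$ values of $t$, for each of which
$S_t\ll\rho/r$. The total is
\[
\ll\sum_{ab\le N}\frac{\rho^2}{nr^2}=P\rho^2\sum_{ab\le N}\frac1{ab}\lessapprox P\rho^2 .
\qedhere
\]
\end{proof}

\section{The second spacing problem}

\begin{lemma}\label{l4}
The number of triples $(t,t',g)\in\cT_Y\times\cT_Y\times\cB^{-1}\cB$ with
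$g\Lambda_t=\Lambda_{t'}$ is $\lessapprox P(1+Y/X)$.
\end{lemma}

\begin{proof}
For $g\in\cB^{-1}\cB$ we have $g_{11},g_{22}=1+O(1/X)$, $g_{12}\ll1/X$ and $g_{21}\ll1$.
Put $\sigma=Pg_{12}\ll X$. The equation $g\Lambda_t=\Lambda_{t'}$ says that, for some
$\gamma\in SL_2(\Z)$,
\begin{equation}\label{mat}
\begin{pmatrix}\gamma_{11}e^{t'-t}&\gamma_{12}e^{t+t'}\\
\gamma_{21}e^{-t-t'}&\gamma_{22}e^{t-t'}\end{pmatrix}
=J^{-1}gJ=\begin{pmatrix}1-\sigma&\sigma\\-\sigma&1+\sigma\end{pmatrix}+O(1/X).
\end{equation}
It suffices to count the triples $(t,t',\gamma)$.

The matrix $J^{-1}gJ$ sends $(1,1)$ to
$\bigl(g_{11}-\frac{g_{21}}{2P},\,g_{11}+\frac{g_{21}}{2P}\bigr)$. These coordinates are
positive and have ratio $1+O(1/P)$. Hence
\begin{equation}\label{mob}
t'=\theta_\gamma(t)+O(1/P),\qquad
\theta_\gamma(t)=\frac12\log\frac{\gamma_{21}+\gamma_{22}e^{2t}}{\gamma_{11}+\gamma_{12}e^{2t}},
\end{equation}
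and $t$ lies in the interval on which the numerator and denominator are both positive. On
that interval $\theta_\gamma$ is increasing, since $\det\gamma=1$. By \eqref{mob}, $\gamma$
and $t$ leave $O(1)$ choices for $t'$.

Suppose that $\gamma_{12}=0$. Then $\sigma\ll1/X$, $\gamma_{11}=\gamma_{22}=1$ and
$\gamma_{21}\ll Y/X$. These matrices give $O(P(1+Y/X))$ triples.

Suppose that $\gamma_{12}\ne0$. Then $|\sigma|\gg1$, because $t+t'\ge0$. So
$q=-\gamma_{12}\gamma_{21}$ is a positive integer with $q\asymp\sigma^2\ll X^2$. As
$\gamma_{11}\gamma_{22}=1-q$, the divisor bound leaves $\lessapprox1$ matrices for each $q>1$.
For $q=1$ all entries of $\gamma$ are bounded, by \eqref{mat}, so the same is true. The ratio
of the off-diagonal entries in \eqref{mat} is
\[
e^{2(t+t')}\gamma_{12}/\gamma_{21}=-1+O\bigl(1/(X\sqrt q)\bigr).
\]
With \eqref{mob}, this confines $t+\theta_\gamma(t)$, and hence $t$, to an interval of length
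$O(1/(X\sqrt q)+1/P)$. Each $\gamma$ thus gives $O(X/\sqrt q)$ triples. The sum over
$q\ll X^2$ is $\lessapprox X^2=P$.
\end{proof}

\section{The large sieve and the completion of the proof of Theorem 2}

Let $Y<P/n$ and $\cT=\{t\in\cT_Y:\Lambda_t\in\cL_1\}$. By Lemmas~\ref{l1} and~\ref{l3}, it
remains to show that $\sum_{t\in\cT}|S_t|\lessapprox Pn^{7/10}$. Define
\[
\nu(\Lambda)=\#\{(t,g)\in\cT\times\cB:\ g\Lambda_t=\Lambda\}.
\]
The function $\nu$ is supported on the compact set $\cO=\bigcup_{t\in\cT}\cB\Lambda_t$,
which lies in $\cL_2$. Average Lemma~\ref{l2} over $g\in\cB$, and use \eqref{unf} and then
H\"older's inequality:
\begin{equation}\label{sieve}
\begin{aligned}
\sum_{t\in\cT}|S_t|&\ll Pn^{7/10}+P\int\nu M^*\,d\mu\\
&\le Pn^{7/10}+P\Bigl(\int\nu\,d\mu\Bigr)^{1/2}\Bigl(\int\nu^2\,d\mu\Bigr)^{1/4}
\Bigl(\int_\cO(M^*)^4\,d\mu\Bigr)^{1/4}.
\end{aligned}
\end{equation}
By \eqref{unf} and Lemma~\ref{l4},
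\begin{equation}\label{nu}
\int\nu\,d\mu=|\cB|\,\#\cT\ll1,\qquad
\int\nu^2\,d\mu=\sum_{t\in\cT}\int_\cB\nu(g\Lambda_t)\,dg\lessapprox1+Y/X .
\end{equation}

The factor $1+Y/X$ is recovered from Theorem 1. The lattice $\Lambda_t$ contains the vector
$e^{-t}N^{-1/2}(\frac12,P)$. Hence every lattice in $\beta_s\cO'$ contains a vector $(u,w)$ with
\[
w\asymp P/\sqrt{NY},\qquad|u/w-s|\le C/X,
\]
where $C$ is a constant. Suppose that $|s-s'|\ge3C/X$ and that a lattice lies in both
$\beta_s\cO'$ and $\beta_{s'}\cO'$. It then contains two vectors whose determinant is nonzero
and of size $\asymp|s-s'|P/(nY)$. Such a determinant is at least $1/n$ in modulus, so
$|s-s'|>cY/P$ for some constant $c\in(0,1)$.

It follows that the sets $\beta_s\cO'$ are pairwise disjoint as $s$ runs over the multiples
of $3C/X$ in $[0,cY/P]$. This interval lies in $[0,1/n]$, and it contains $Z\gg1+Y/X$ such
multiples. Theorem 1 gives
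\[
\int_\cO(M^*)^4\,d\mu\lessapprox\frac{n^{14/5}}{1+Y/X}.
\]
With \eqref{sieve} and \eqref{nu}, this yields $\sum_{t\in\cT}|S_t|\lessapprox Pn^{7/10}$.
Theorem 2 is proved.\qed

\section{Applications to the mean square of $|\zeta(\frac12+it)|$}

We use Atkinson's formula \cite{A}, as stated in \cite[Lemma 4]{I}. For large $T$ and
$T/2\le t\le2T$, it gives $E(t)=\Sigma_1(t)+\Sigma_2(t)+O(\log^2T)$, where
\begin{align*}
\Sigma_1(t)&=\Bigl(\frac{2t}\pi\Bigr)^{1/4}\sum_{m\le T}(-1)^m\frac{d(m)}{m^{3/4}}\,
 A\Bigl(\frac{\pi m}{2t}\Bigr)\cos f(t,m),\\
\Sigma_2(t)&=-2\sum_{m\le L(t)}\frac{d(m)}{m^{1/2}}\Bigl(\log\frac t{2\pi m}\Bigr)^{-1}
 \cos\Bigl(t\log\frac t{2\pi m}-t+\frac\pi4\Bigr),
\end{align*}
with
\begin{gather*}
A(x)=\frac{\sqrt x}{(1+x)^{1/4}\arsinh\sqrt x},\qquad
L(t)=\frac t{2\pi}+\frac T2-\Bigl(\frac{T^2}4+\frac{Tt}{2\pi}\Bigr)^{1/2},\\
f(t,m)=2t\arsinh\sqrt{\frac{\pi m}{2t}}+\sqrt{2\pi mt+\pi^2m^2}-\frac\pi4 .
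\end{gather*}
The function $A$ is smooth on $[0,\infty)$.

\begin{proof}[Proof of Theorem 4]
Let $0<\ve<1/100$ and $U=T^{16/51+\ve}$. We begin with the usual smoothing (compare
\cite[Lemma 2]{I}). Fix a smooth function $\phi\ge0$, supported in $[0,1]$, with integral $1$.
Since $|\zeta|^2\ge0$,
\[
E(T-y)-O(U\log T)\le E(T)\le E(T+y)+O(U\log T)\qquad(0\le y\le U).
\]
It therefore suffices to show that the two averages $\int E(T\pm Uy)\phi(y)\,dy$ are
$O(U\log T)$. Below, $t=T\pm Uy$.

In $\Sigma_2$ we may replace $L(t)$ by $L(T)$, with error $O(UT^{-1/2+\ve})=O(1)$. As
$L(T)<T/40$, the phases have $t$-derivative $\log(t/2\pi m)\ge1$. One integration by parts
bounds the average of $\Sigma_2$ by $O(1+U^{-1}T^{1/2}\log T)=O(U)$.

Split $\Sigma_1$ by a smooth partition of unity into $O(\log T)$ pieces, each supported on a
range $N\le m\le4N$ with $N$ a power of $2$. The pieces with $N<1$ are $O(T^{1/4})$. We have
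\[
\partial_tf=2\arsinh\sqrt{\pi m/2t}\asymp\sqrt{m/T},\qquad
\partial_t^jf\ll T^{1-j}\sqrt{m/T}\quad(j\ge2).
\]
If $N>T^{19/51}$, then $U\sqrt{m/T}\ge T^\ve$. Repeated integration by parts shows that the
average of such a piece is $O(1)$.

For $1\le N\le T^{19/51}$ we fix $t$. With $r=\sqrt{m/N}$, Taylor's formula gives
\[
\frac{f(t,m)}{2\pi}=-\frac18+Fr+Dr^3+O(N^{5/2}T^{-3/2}),\qquad
F=\sqrt{\frac{2tN}\pi},\quad D=\frac{N^2}{6F}.
\]
The error term is a tame function of $r\in[1,2]$. The piece is thus the real part of
$T^{1/4}N^{-3/4}S$, with $S$ as in Theorem 2. The condition $N\ll F^{19/35}$ holds because
$N\le T^{19/51}$. So the piece is
\[
\ll T^{1/4+\ve}N^{-1/20}(TN)^{3/50}=T^{31/100+\ve}N^{1/100}\le T^{16/51+\ve}=U .
\]
Summing over $N$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $U=t^c$ with $c>16/51$. If $c<1$, then for large $t$ Theorem 4 gives
\[
I(t,U)=\frac{E(t+U)-E(t-U)}{2U}+O(\log t)=O(\log t).
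\]
If $c\ge1$, we use the fact that $|\zeta(\frac12+i\tau)|$ is even in $\tau$, which gives
\[
I(t,U)\le\frac1U\int_0^{2U}\bigl|\zeta(\tfrac12+i\tau)\bigr|^2d\tau\ll\log U\ll\log t .
\qedhere
\]
\end{proof}

\end{document}
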